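\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[1]{wide}
\setlist[enumerate]{label=\rm(\roman*)}
\usepackage[colorlinks, linktocpage, citecolor=blue, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand\kk{\mathbf{k}}
\newcommand\bG{\mathbb{G}}
\newcommand\bP{\mathbb{P}}
\newcommand\bQ{\mathbb{Q}}
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Bl{Bl}
\DeclareMathOperator\End{End}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Ker{Ker}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Pic{Pic}

\numberwithin{equation}{section}

\title[Linear groups as automorphism groups]
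{Linear groups with infinitely many components as automorphism groups
of smooth projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a group scheme, locally of finite type over an algebraically closed
field of characteristic zero, whose group of components contains no free
subgroup of rank two. We prove that $G$ is the automorphism group scheme of a
simply connected smooth projective variety exactly when it has a faithful
finite-dimensional representation and its group of components is virtually
polycyclic. With no assumption on the components, we also prove that the
automorphism group of a smooth projective variety with a nonzero Chern number
is linear. This applies to all rationally connected varieties.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The automorphisms of a projective variety $X$ form a group scheme $\Aut(X)$,
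locally of finite type \cite{MO}. It is an extension of a discrete group
$\pi_0\Aut(X)$ by a connected algebraic group $\Aut^0(X)$. The inverse problem
asks which group schemes arise in this manner.

Much is known for groups of finite type. There is no restriction on $\Aut^0(X)$
\cite{Br14,BS}. An abelian variety is a full automorphism group precisely when
its group automorphisms are finite in number: this is due to Lombardo and Maffei
over the complex numbers \cite{LM}, to Blanc and Brion over algebraically closed
fields \cite{BB}, and to Florence over all fields \cite{Fl1}. Florence has also
realized every linear algebraic group \cite{Fl2}.

Groups with infinitely many components are far less understood. The group
$\pi_0\Aut(X)$ is arithmetic if $X$ is normal and almost homogeneous
\cite{Br18}, but in general it need not be finitely generated \cite{Les,DO}.
There is also the question of how the discrete and the connected parts can be
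glued together. By the Tits alternative, $\pi_0\Aut(X)$ either contains a free
group of rank two or is virtually solvable. We solve the inverse problem in the
second case, for all groups with affine neutral component. We work over an
algebraically closed field $\kk$ of characteristic zero, and call a group scheme
\emph{linear} if it has an injective homomorphism to some $\GL_n$. The image is
not required to be closed.

\begin{maintheorem}\label{thm:A}
Let $G$ be a group scheme, locally of finite type over $\kk$, such that
$\pi_0(G)$ contains no free subgroup of rank two. The following are equivalent.
\begin{enumerate}
\item\label{A1} $G\simeq\Aut(X)$ for some simply connected smooth projective
variety $X$.
\item\label{A2} $G^0$ is affine, and $G\simeq\Aut(X)$ for some projective
variety $X$.
\item\label{A3} $\pi_0(G)$ is virtually polycyclic, $G^0$ is affine, and every
character of $G^0$ has a positive power which extends to a subgroup of finite
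index of $G$.
\item\label{A4} $\pi_0(G)$ is virtually polycyclic, and $G$ is linear.
\end{enumerate}
In \ref{A1}, one can choose $X$ with nonzero Euler characteristic.
\end{maintheorem}

When $\pi_0(G)$ is finite, this recovers the theorem of \cite{Fl2} over $\kk$.
When $G^0$ is trivial, it says that every virtually polycyclic group is an
automorphism group, including those which are not arithmetic \cite{GP}.
More generally, if $G^0$ is affine with no nontrivial character, then
\emph{every} extension of a virtually polycyclic group by $G^0$ occurs.
For instance, the central extension of $\bZ^2$ by $\bG_a$ in which the two
generators have commutator $1\in\kk$ is an automorphism group. So
$\Aut(X)\to\pi_0\Aut(X)$ need not split over any subgroup of finite index.

On the other hand, condition \ref{A3} is an obstruction that has no counterpart
for groups of finite type. The central extension of $\bZ^2$ by $\bG_m$ with
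commutator $q\in\kk^*$ is the automorphism group of a projective variety if and
only if $q$ is a root of unity.

Our second result shows that linearity persists in the presence of free
subgroups, under a numerical assumption on $X$.

\begin{maintheorem}\label{thm:B}
Let $X$ be a smooth projective variety over $\kk$ having a nonzero Chern number.
Then $\Aut(X)$ is linear.
\end{maintheorem}

The assumption holds if the Euler characteristic of $X$, or $\chi(\cO_X)$, is
nonzero. In particular, an abstract group acts faithfully on some rationally
connected smooth projective variety if and only if it embeds in some
$\GL_n(\kk)$. The classical source of linear representations is the space of
sections of an invariant big line bundle, which forces the group to be of finite
type (see \cite[Lem.~2.3]{Br18}). We use instead the total cohomology of a line
bundle on the flag bundle of $X$, with no positivity at all.

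The obstruction in Theorem~\ref{thm:A} comes from averaging over an invariant
measure on the points of $X$ in a local field. As in \cite{BB,Fl2,Les}, our
varieties are obtained by blowing up. We take two ideas from Lesieutre
\cite{Les}: controlling the automorphisms of a blow-up by the projective spaces
it contains, and using elliptic surfaces to prescribe the action on a rational
curve. The main point is to realize a polycyclic group \emph{together with an
arbitrary faithful representation}, whose eigenvalues may be transcendental.
Kummer varieties provide the integral part of the representation, and rational
elliptic surfaces provide the rest.

We do not settle the inverse problem when $\pi_0(G)$ contains a free subgroup
of rank two, nor when $G^0$ is not affine. In the latter case there are further
obstructions, see \cite[Thm.~2]{Br18}.

The text is organized as follows. Section~\ref{sec:prelim} gathers the results
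that we quote. Section~\ref{sec:nec} proves
\ref{A1}$\Rightarrow$\ref{A2}$\Rightarrow$\ref{A3}$\Rightarrow$\ref{A4}.
Section~\ref{sec:first} sets up operations that produce new automorphism groups
from given ones, and Section~\ref{sec:X} applies them to prove
\ref{A4}$\Rightarrow$\ref{A1}. Theorem~\ref{thm:B} is proved in
Section~\ref{sec:B}, which only depends on Section~\ref{sec:prelim}.

\section{Preliminaries and notation}\label{sec:prelim}

Varieties are integral, and points are $\kk$-points. A \emph{locally algebraic
group} is a group scheme $G$, locally of finite type over $\kk$. It is smooth,
and we identify it with its group of points. We write $G^0$ for its neutral
component and $\pi_0(G)=G/G^0$. A homomorphism between the groups of points of
two locally algebraic groups is a morphism as soon as it is one on the neutral
component. The group $G^0$ has no proper subgroup of finite index. In
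particular, $G$ is discrete if its group of points is residually finite.

Representations are finite-dimensional and algebraic on $G^0$; \emph{faithful}
means injective. By inducing representations, $G$ is linear whenever a subgroup
of finite index is. We denote by $\Gamma_n(\ell)$ the kernel of
$\GL_n(\bZ)\to\GL_n(\bZ/\ell)$. We will use the following facts.

\begin{enumerate}[label=\rm(F\arabic*)]
\item\label{F1} Let $X$ be a projective variety, and $N^1(X)$ the lattice of line
bundles up to numerical equivalence. The kernel of $\Aut(X)\to\GL(N^1(X))$ is of
finite type, since the graphs of its elements have the same Hilbert polynomial
as the diagonal.

\item\label{F2} If $X$ is smooth and projective with trivial Albanese variety,
then $\Aut^0(X)$ is affine (Nishi and Matsumura, see \cite{Br10}).

\item\label{F3} A subgroup of $\GL_n(\bZ)$ with no free subgroup of rank two is
virtually solvable \cite{Tits}, and hence virtually polycyclic (Malcev). Every
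virtually polycyclic group embeds in some $\GL_n(\bZ)$ (Auslander and Swan).
Such groups are finitely presented and virtually torsion-free, and their class
is stable under subgroups, quotients and extensions. See \cite{Segal}.

\item\label{F4} Let $N\subset\GL_n(\kk)$ be a finitely generated group of
unipotent matrices, with closure $\overline N$. Then $\dim\overline N$ is at most
the Hirsch length of $N$. If $N\subset\GL_n(\bZ)$, then equality holds, and $N$
has finite index in $\overline N\cap\GL_n(\bZ)$ (Malcev, see
\cite[Chap.~II]{Rag} and \cite[Chap.~6]{Segal}).

\item\label{F5} If $K$ is a finitely generated field and $q\in K^*$ has infinite
order, then $K$ embeds in a local field in which $|q|\neq1$
\cite[Lem.~4.1]{Tits}.

\item\label{F6} Every projective variety has a projective desingularization to
which the action of its automorphism group lifts. If $Z$ is a proper closed
subset of a smooth variety $Y$, there is a sequence of blow-ups along smooth
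centers lying over $Z$ after which the preimage of $Z$ is a divisor, and such
that every automorphism of $Y$ preserving $Z$ lifts at each step and preserves
each center \cite[Thms.~3.35, 3.36]{Kollar}.
\end{enumerate}

\section{Proof of Theorem \ref{thm:A}: the necessary conditions}\label{sec:nec}

A simply connected smooth projective variety has trivial Albanese variety, so
\ref{A1}$\Rightarrow$\ref{A2} follows from \ref{F2}. The next implication rests
on the following lemma.

\begin{lemma}\label{lem:mean}
Let $\Gamma$ be a virtually polycyclic group, acting on a nonempty projective
scheme $Y$ and compatibly on a line bundle $L$. Let $\gamma\in[\Gamma,\Gamma]$
act trivially on $Y$, and by a scalar $q\in\kk^*$ on $L$. Then $q$ is a root of
unity.
\end{lemma}

\begin{proof}
As $\Gamma$ is finitely generated, all the data are defined over a finitely
generated subfield $K\subset\kk$, which we choose so that $Y(K)\neq\emptyset$.
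Suppose that $q$ has infinite order. By \ref{F5}, we may embed $K$ in a local
field $K_v$ in which $|q|\neq1$. The space $Y(K_v)$ is compact and nonempty.
Since $\Gamma$ is amenable, it preserves a probability measure $\nu$ on this
space. Choose a continuous norm on $L$ over $Y(K_v)$, and set
\[ c(g,y)=\log\frac{\|g\cdot e\|}{\|e\|}
\qquad(g\in\Gamma,\ y\in Y(K_v),\ e\in L_y\setminus\{0\}). \]
Then $c(gh,y)=c(g,hy)+c(h,y)$, so $g\mapsto\int c(g,y)\,d\nu(y)$ is a
homomorphism $\Gamma\to\bR$. It sends $\gamma\in[\Gamma,\Gamma]$ to
$\log|q|\neq0$, which is absurd.
\end{proof}

\begin{proposition}\label{prop:char}
In Theorem~\ref{thm:A}, \ref{A2} implies \ref{A3}.
\end{proposition}

\begin{proof}
The group $\pi_0(G)$ is virtually polycyclic by \ref{F1} and \ref{F3}. By
\ref{F6}, $G$ acts faithfully on a smooth projective variety, which we again
call $X$.

Let $T$ be a maximal torus of $G^0$. The maximal tori being conjugate, we have
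$G=G^0N_G(T)$. The fixed locus $X^T$ is smooth and nonempty. For each of its
components $Y_j$, decompose the normal bundle into weight subbundles
$\cN_{j,\chi}$. There are finitely many pairs $(j,\chi)$ with
$\cN_{j,\chi}\neq0$, and $N_G(T)$ permutes them. The weights $\chi$ in these pairs
generate the character group of $T$, because $T$ acts faithfully on the tangent
space at any fixed point.

Let $C\subset N_G(T)$ be the subgroup fixing all these pairs. It centralizes $T$,
and $G_1=G^0C$ has finite index in $G$. The centralizer of $T$ in $G^0$ is
connected, of the form $T\times U_0$ with $U_0$ unipotent. Hence
$C\cap G^0=T\times U_0$, and $\overline C=C/U_0$ is a central extension of
$\pi_0(G_1)$ by $T$. Choose a finitely generated subgroup
$\Gamma\subset\overline C$ such that $\overline C=T\Gamma$. The central subgroup
$\Gamma\cap T$ is finitely generated, as $\pi_0(G_1)$ is finitely presented. So
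$\Gamma$ is virtually polycyclic.

We claim that the group
\[ F=T\cap[\overline C,\overline C]=T\cap[\Gamma,\Gamma] \]
is finite. Take a pair $(j,\chi)$ as above, and let $Y\subset Y_j$ be the reduced
fixed locus of $U_0$. It is stable under $C$, and nonempty by Borel's fixed point
theorem. The group $U_0$ acts trivially on $L=\det(\cN_{j,\chi})|_Y$, so
$\overline C$ acts on $L$. The torus $T$ acts by $\chi^r$, where $r>0$ is the
rank of $\cN_{j,\chi}$. By Lemma~\ref{lem:mean}, $\chi(t)$ is a root of unity for
all $t\in F$. As this holds for all pairs, $F$ is a torsion group. It is also
abelian and finitely generated, whence the claim.

Now let $\theta$ be a character of $G^0$, and $e$ the order of $F$. Then
$\theta^e|_T$ is trivial on $F$. Since $\kk^*$ is divisible, it extends to a
homomorphism $\overline C\to\kk^*$. We get a character $\psi$ of $C$ which agrees
with $\theta^e$ on $C\cap G^0$. Also, $\theta$ is invariant under conjugation by
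$C$, being determined by its restriction to $T$. Thus
$gc\mapsto\theta^e(g)\psi(c)$, for $g\in G^0$ and $c\in C$, is a character of
$G_1$ extending $\theta^e$.
\end{proof}

To pass from \ref{A3} to \ref{A4}, we adapt the method for extending
representations used by Hochschild and Mostow \cite{HM} and by Swan \cite{Swan}.

\begin{lemma}\label{lem:ext}
Consider a semidirect product $H\rtimes A$ of locally algebraic groups, where
$H^0$ is affine and $\pi_0(H)$ is finitely generated. Let $\rho$ be a
representation of $H$ whose semisimplification $\sigma$ is invariant under $A$ up
to isomorphism. Then there is a representation $M$ of $H\rtimes A$ such that:
\begin{enumerate}
\item\label{ext1} the kernel of $M|_H$ is contained in $\Ker(\rho)$;
\item\label{ext2} every composition factor of $M|_H$ occurs in $\sigma$;
\item\label{ext3} if $\rho$ is unipotent, and $A=\bZ$ acts unipotently on
$H/[H,H]$, then $M$ is unipotent.
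\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kk[H]$ be the group algebra of the abstract group $H$, and $I$ the
annihilator of $\sigma$. It is a two-sided ideal of finite codimension, stable
under $A$. Let $m=\dim\rho$, and let $M$ be the space of regular functions on $H$
whose linear extension to $\kk[H]$ vanishes on $I^m$.

The group $H$ has a dense finitely generated subgroup $\Gamma$. Indeed, $H^0$ is
generated by finitely many copies of $\bG_a$ and $\bG_m$, each of which has a
dense cyclic subgroup. So $M$ embeds in the dual of
$\kk[\Gamma]/(I\cap\kk[\Gamma])^m$. In a finitely generated algebra, the powers
of an ideal of finite codimension have finite codimension. Hence $M$ is
finite-dimensional.

The formulas $(h\cdot f)(x)=f(xh)$ and $(a\cdot f)(x)=f(a^{-1}xa)$ make $M$ a
representation of $H\rtimes A$. It contains the matrix coefficients of $\rho$,
which gives \ref{ext1}. It is annihilated by $I^m$, so its composition factors are
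modules over $\kk[H]/I$, which gives \ref{ext2}.

In the situation of \ref{ext3}, $I$ is the augmentation ideal, so that
$I/I^2\simeq H/[H,H]\otimes_\bZ\kk$. As $I^i/I^{i+1}$ is a quotient of
$(I/I^2)^{\otimes i}$, the group $A$ acts unipotently on $\kk[H]/I^m$, and hence
on $M$. The normal subgroup $H$ acts unipotently as well, and \ref{ext3} follows.
\end{proof}

\begin{proposition}\label{prop:lin}
In Theorem~\ref{thm:A}, \ref{A3} implies \ref{A4}.
\end{proposition}

\begin{proof}
We are free to replace $G$ with a subgroup of finite index. Write
$G^0=U\rtimes R$, where $U$ is the unipotent radical and $R$ is reductive, and
identify $R$ with the neutral component of $G/U$. Let $Z$ be the center of $R$.

By \ref{A3}, we may assume that there is a homomorphism
$\varphi\colon G/U\to\bG_m^s$ whose restriction to $Z^0$ is an isogeny. Then $G/U$
centralizes $Z^0$. Since $[R,R]$ has finitely many outer automorphisms, we may
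further assume that $G/U$ acts on $R$ by inner automorphisms. Let $C$ be the
centralizer of $R$ in $\Ker(\varphi)$. Then $G/U=RC$, and $R\cap C$ is finite. So
$C$ is virtually polycyclic, and has a torsion-free subgroup $\Delta$ of finite
index. We are thus reduced to the case where
\[ G/U=R\times\Delta,\qquad G=Q\rtimes R, \]
with $Q$ the preimage of $\Delta$. As $R\times\Delta$ is linear by \ref{F3}, it
is enough to find a representation of $G$ which is faithful on $U$.

Embed $\Delta$ in $\GL_n(\bZ)$. After shrinking $\Delta$, the closure of the image
of $Q$ in $\GL(\Lie U)\times\GL_n$ is connected and solvable. The normal subgroup
$K=U[Q,Q]$ of $G$ has a unipotent image there. Thus $K$ acts unipotently on
$\Lie U$, and $K/U$ is finitely generated, torsion-free and nilpotent. Shrinking
$Q$ again, while keeping $K$ unchanged, we get $G/K=R\times\bZ^r$. There is then
a chain
\[ U=H_0\subset H_1\subset\dots\subset H_b=K\subset H_{b+1}=KR\subset\dots
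\subset H_{b+r+1}=G \]
with $H_{i+1}=H_i\rtimes A_i$, where $A_b=R$, and the other $A_i$ are infinite
cyclic subgroups of $Q$. The part below $K$ comes from a central series of $K/U$.

We show by induction that $H_i$ has a representation which is faithful on $U$
and unipotent on $H_i\cap K$. This is clear for $i=0$. If $i<b$, then $A_i$ acts
unipotently on the abelianizations of $U$ and of $H_i/U$, hence on that of $H_i$.
So we pass from $H_i$ to $H_{i+1}$ by Lemma~\ref{lem:ext}\ref{ext1} and
\ref{ext3}. If $i\geq b$, then the semisimplification of our representation
factors through $H_i/K$, on which $A_i$ acts trivially. So we conclude by
Lemma~\ref{lem:ext}\ref{ext1} and \ref{ext2}.
\end{proof}

\section{Proof of Theorem \ref{thm:A}: first steps towards the converse}
\label{sec:first}

We call a variety \emph{admissible} if it is smooth, projective, and has no
nontrivial connected \'etale cover. This class is stable under products and under
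blow-ups along smooth centers.

\subsection{Stabilizers}
The proof of the first lemma follows Step~3 of \cite{Les}.

\begin{lemma}\label{lem:blow}
Let $Y$ be admissible, $Z\subsetneq Y$ a smooth closed subscheme, and $G$ the
stabilizer of $Z$ in $\Aut(Y)$. There is an admissible variety $X$ with
$\Aut(X)\simeq G$, which contains $Y$ and $\Bl_Z(Y)$ as closed $G$-subvarieties.
\end{lemma}

\begin{proof}
Choose a smooth hypersurface $S$ of dimension $d>\max(\dim Y,2)$ and degree at
least $d+3$, with trivial automorphism group \cite{Poonen}. It is admissible, of
general type, and has Picard number one. A morphism from $S$ or $\bP^d$ to a
projective variety is constant or finite. Hence all morphisms $S\to Y$ and
$\bP^d\to Y$ are constant. So are all morphisms $\bP^d\to S$, as $S$ is not
unirational.

It follows that every automorphism of $Y\times S$ permutes the fibers of the
projection to $Y$. Since $\Aut(S)$ is trivial, we obtain
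\begin{equation}\label{eq:YS}
\Aut(Y\times S)=\Aut(Y).
\end{equation}
Pick $s\in S$, and let $\pi\colon X\to Y\times S$ be the blow-up of
$Z\times\{s\}$. Its nontrivial fibers are projective spaces of dimension at least
$d$. So for any $g\in\Aut(X)$, both $\pi\circ g$ and $\pi\circ g^{-1}$ are constant
on the fibers of $\pi$. Thus $g$ descends to an automorphism of $Y\times S$,
which preserves $Z\times\{s\}$. Therefore $G\to\Aut(X)$ is bijective.

The variety $X$ contains $Y\times\{s'\}$ for $s'\neq s$, and restriction to this
subvariety is a morphism $\Aut(X)\to G$ inverse to the previous one. Finally, the
strict transform of $Y\times\{s\}$ is $\Bl_Z(Y)$.
\end{proof}

\begin{proposition}\label{prop:stab}
Let $Y$ be admissible, let $Z_1,\dots,Z_m$ be closed subsets, and let
$G\subset\Aut(Y)$ be the subgroup preserving each $Z_i$. There is an admissible
variety $X$ with $\Aut(X)\simeq G$, which contains $Y$ as a closed
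$G$-subvariety.
\end{proposition}

\begin{proof}
Since $X$ is to contain $Y$, we can treat the subsets one after the other. So
consider a single subset $Z$. Using \eqref{eq:YS} to replace $(Y,Z)$ with
$(Y\times S,Z\times\{s\})$, we may assume that $Z$ has codimension at least two.

Let $Y_l\to\dots\to Y_0=Y$ be as in \ref{F6}, with centers $C_i\subset Y_i$. The
preimage of $Z$ in $Y_l$ is a divisor, so $Z$ is the union of the images of the
$C_i$. Let $G_0=\Aut(Y)$, and let $G_{i+1}$ be the stabilizer of $C_i$ in $G_i$;
it acts on $Y_{i+1}$. Then $G_l=G$.

Set $X_0=Y$. Suppose that $X_i$ is admissible, with $\Aut(X_i)=G_i$, and contains
$Y$ and $Y_i$ equivariantly. Lemma~\ref{lem:blow}, applied to $C_i\subset X_i$,
gives $X_{i+1}$ with $\Aut(X_{i+1})=G_{i+1}$. This variety contains $X_i\supset Y$
and $\Bl_{C_i}(X_i)\supset Y_{i+1}$. We take $X=X_l$.
\end{proof}

The \emph{axes} of a product $X_1\times\dots\times X_d$ through a point
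$(x_1,\dots,x_d)$ are the subvarieties obtained by letting a single coordinate
vary.

\begin{lemma}\label{lem:axes}
Let $X_1,\dots,X_d$ be projective varieties, with $d\geq2$. The automorphisms of
their product which preserve each axis through $(x_1,\dots,x_d)$ are the products
$g_1\times\dots\times g_d$, where $g_i\in\Aut(X_i)$ fixes $x_i$.
\end{lemma}

\begin{proof}
For $j\neq i$, the $j$-th coordinate of such an automorphism is constant on the
$i$-th axis. By the rigidity lemma \cite[\S4]{Mumford}, it does not depend on the
$i$-th variable. The common point of the axes is fixed.
\end{proof}

\subsection{Realizable representations}
For a vector space $V$, let $\overline V=\bP(V\oplus\kk)$ be its projective
completion, on which $\GL(V)$ acts faithfully. Let $V$ be a representation of a
locally algebraic group $G$. We say that the pair $(G,V)$ is \emph{realizable} if
there are an admissible variety $X$, an isomorphism $G\simeq\Aut(X)$, and an
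equivariant closed immersion $\overline V\to X$. In this case, $G$ fixes the point
$0\in\overline V\subset X$. Moreover, $(G,V')$ is then realizable for every
subrepresentation $V'\subset V$.

\begin{lemma}\label{lem:op}$ $
\begin{enumerate}
\item\label{op1} $(\GL(V),V)$ is realizable.
\item\label{op2} Let $X$ be admissible, and $V_1,\dots,V_m$ representations of
$G=\Aut(X)$, where $m\geq1$. If $X$ contains each $\overline{V_j}$ equivariantly,
then $(G,\bigoplus_jV_j)$ is realizable.
\item\label{op3} If $(G_1,V_1)$ and $(G_2,V_2)$ are realizable, then so is
$(G_1\times G_2,V_1\oplus V_2)$.
\item\label{op4} Let $(G,V)$ be realizable, $H\subset\GL(V)$ a closed subgroup,
and $G'$ its preimage in $G$. Then $(G',W)$ is realizable for every
representation $W$ of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case, we exhibit the group as a stabilizer and apply
Proposition~\ref{prop:stab}.

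\ref{op1} The group $\GL(V)$ is the stabilizer of the origin and of the
hyperplane at infinity $V_\infty\subset\overline V$.

\ref{op2} Let $V=\bigoplus_jV_j$, and let $x\in X$ be a fixed point. By
Lemma~\ref{lem:axes}, the automorphisms of $X\times\overline V$ which preserve
$\{x\}\times V_\infty$ and each axis through $(x,0)$ form the group
$G\times\GL(V)$. The graph of the inclusion $\overline{V_j}\to\overline V$ is a
closed subset of $X\times\overline V$. It is preserved by $(g,h)$ if and only if
$h$ agrees with $g$ on $V_j$. So the stabilizer of all these subsets is a copy
of $G$, which acts on $\{x\}\times\overline V$ as required.

\ref{op3} Take the stabilizer of the two axes of $X_1\times X_2$ through
$(0,0)$, where $X_i$ realizes $(G_i,V_i)$, and use \ref{op2}.

\ref{op4} First let $W=V$. The space $\End(V)$, with $G$ acting by left
multiplication, is a sum of copies of $V$. By \ref{op2}, we may thus assume that
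$X$ contains $\overline{\End(V)}$. The closure of $H$ in this projective space
meets $\GL(V)$ in $H$, so its stabilizer is $G'$.

For an arbitrary $W$, the pair $(G\times\GL(W),V\oplus W)$ is realizable by
\ref{op1} and \ref{op3}. Apply the first case to this pair and to the graph of
$H\to\GL(W)$. This shows that $(G',V\oplus W)$ is realizable, and hence so is
$(G',W)$.
\end{proof}

\begin{lemma}\label{lem:index}
Let $V$ be a faithful representation of a discrete group $\Pi$, and $\Pi_1$ a
subgroup of finite index. If $(\Pi_1,V)$ is realizable, then so is $(\Pi,V)$.
\end{lemma}

\begin{proof}
Let $X$ realize $(\Pi_1,V)$, and let $t_1,\dots,t_d$ represent the cosets in
$\Pi/\Pi_1$. We may assume that $d\geq2$. By Lemma~\ref{lem:axes}, the
automorphisms of $X^d$ which preserve the union of the axes through $(0,\dots,0)$
are the maps
\[ (y_i)\longmapsto(y'_i),\qquad y'_{s(i)}=g_iy_i, \]
where $s$ is a permutation and $g_i\in\Pi_1$. Consider the closed subvariety
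\[ D=\{(t_1^{-1}v,\dots,t_d^{-1}v)\mid v\in\overline V\}\simeq\overline V. \]
As $\Pi$ acts faithfully on $\overline V$, the above map preserves $D$ if and only
if the element $h=t_{s(i)}g_it_i^{-1}$ of $\Pi$ is independent of $i$. It then
acts on $D$ as $h$. Each $h\in\Pi$ arises from exactly one choice of
$(s,g_1,\dots,g_d)$, determined by $ht_i=t_{s(i)}g_i$. So the stabilizer of $D$
and of the union of the axes is $\Pi$, and Proposition~\ref{prop:stab} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:A}: the construction of $X$}\label{sec:X}

We now provide the two building blocks, and then assemble them.

\subsection{Kummer varieties}

\begin{lemma}\label{lem:kummer}
The pair $(\Gamma_n(\ell),\kk^n)$ is realizable for all $n\geq1$ and $\ell\geq3$.
\end{lemma}

\begin{proof}
Let $E$ be an elliptic curve defined over $\bQ$, without complex multiplication.
Let $A=E^n\times E$, and let $\widetilde A$ be the blow-up of $A$ at its
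$2$-torsion points. The Kummer variety $Y=\widetilde A/\{\pm1\}$ is admissible
\cite{Spanier}. Let $D\subset Y$ be the branch divisor, and
$D_0=\bP(\kk^n\oplus\kk)$ its component over the origin of $A$.

Since $\Pic(Y)$ is torsion-free, $\widetilde A$ is the only normal double cover
of $Y$ with branch divisor $D$. So every automorphism of $Y$ preserving $D$ lifts
to $\widetilde A$, and then descends to its Albanese variety $A$. Hence the
automorphisms preserving $D$ and $D_0$ form the group $\GL_{n+1}(\bZ)/\{\pm1\}$.
Those which also preserve the images of $E^n\times\{0\}$ and of $\{0\}\times E$
are represented by the matrices $\mathrm{diag}(g,1)$, for a unique
$g\in\GL_n(\bZ)$. For this action, $D_0$ is the projective completion of $\kk^n$.

Choose $p\in E$ of order $\ell$. As $p\neq-p$, the element $g$ fixes the image of
$(x,p)$ for every $x\in E^n[\ell]$ if and only if $g\in\Gamma_n(\ell)$. We conclude
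by Proposition~\ref{prop:stab}.
\end{proof}

\subsection{Rational elliptic surfaces}
Let $J$ be the representation of $\bZ$ in which $n$ acts on $\kk^2$ by
$(z,z')\mapsto(z+nz',z')$. The pair $(\bZ,J)$ is realizable: apply
Lemma~\ref{lem:op}\ref{op4} to $\Gamma_2(3)$ and to the upper unitriangular group.
For $\mu\in\kk^*$, let $\kk_\mu$ be the line on which $n$ acts by $\mu^n$.

\begin{lemma}\label{lem:ell}
The pair $(\bZ,J\oplus\kk_\mu)$ is realizable for every $\mu\in\kk^*$.
\end{lemma}

\begin{proof}
For $\mu=1$, this follows from Lemma~\ref{lem:op}\ref{op4}. Otherwise, write
$\mu=\lambda^2$ with $\lambda\neq0,\pm1$, and set
\[ w=\frac{1+\lambda}{1-\lambda},\qquad x_0=w^2-1,\qquad y_0=wx_0. \]
These three scalars are nonzero. The elliptic curve over $\kk(t)$ with equation
\begin{equation}\label{eq:weier}
y^2=x^3+x^2+t(x-x_0)
\end{equation}
has the point $P=(x_0,y_0)$. Let $S\to\bP^1$ be its relatively minimal model, a
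rational elliptic surface, and let $f\in\Aut(S)$ be the translation by $2P$. We
describe the action of $f$ on two fibers, referring to \cite{SS} for the
standard facts on elliptic surfaces.

The fiber at $t=0$ is the nodal cubic $y^2=x^3+x^2$; the surface
\eqref{eq:weier} is smooth at the node because $x_0\neq0$. The function
$(y-x)/(y+x)$ identifies the smooth locus of this cubic with $\bG_m$, and takes
the value $\lambda$ at $P$. Let $\widetilde S\to S$ be the blow-up of the node.
Then $f$ lifts to $\widetilde S$, and the strict transform of the cubic is
equivariantly isomorphic to $\overline{\kk_\mu}$.

At $t=\infty$, we set $\tau=1/t$, $\xi=x/t^2$ and $\eta=y/t^3$, and obtain
\[ \eta^2=\xi^3+\tau^2\xi^2+\tau^3\xi-x_0\tau^5. \]
This fiber has type $\mathrm{III}^*$, with eight components. By the Shioda--Tate
formula, the Mordell--Weil group has rank at most $10-2-7=1$. Let
$\Theta\simeq\bP^1$ be the component which meets the zero section. It is the
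closure of $\bG_a$, the smooth locus of the cubic $\eta^2=\xi^3$. The duplication
formula gives
\[ x(2P)=\Big(\frac{t+3x_0^2+2x_0}{2y_0}\Big)^2-1-2x_0. \]
So $\xi(2P)$ takes the nonzero value $1/(4y_0^2)$ at $\tau=0$, and the section
$2P$ meets $\Theta$ at a nonzero element of $\bG_a$. We choose the coordinate $z$
on $\bG_a$ so that $f$ acts by $z\mapsto z+1$.

\emph{Claim: an automorphism $h$ of $S$ over $\bP^1$ which fixes $\Theta$
pointwise is trivial.} The $j$-invariant is nonconstant, as it has a pole at
$t=0$. So $h$ acts on the generic fiber by $u\mapsto\varepsilon u+Q$, where
$\varepsilon=\pm1$ and $Q$ is a section. Since $h$ preserves $\Theta$, this section
meets $\Theta$ at some $z(Q)\in\bG_a$, and $h$ acts on $\Theta$ by
$z\mapsto\varepsilon z+z(Q)$. Hence $\varepsilon=1$ and $z(Q)=0$. The sections
meeting $\Theta$ form a group of rank at most one, on which $z$ is a homomorphism
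with $z(2P)=1$. Thus $Q$ is a torsion section. It meets the zero section, and
the characteristic is zero, so $Q=0$. The claim is proved.

Let $X_0$ realize $(\bZ,J)$. The closure of $\{(z,1)\}$ in $\overline J$ is a line
$\Lambda\subset X_0$, on which $n$ acts by $z\mapsto z+n$. Let $p\in\Theta$ be the
point $z=\infty$. In $\widetilde S\times X_0$, consider the following closed
subsets:
\begin{itemize}
\item the two axes through $(p,0)$;
\item the exceptional curve and three smooth fibers, in $\widetilde S\times\{0\}$;
\item the graph of the isomorphism $\Theta\to\Lambda$ given by the coordinate $z$.
\end{itemize}
All of them are preserved by $(f,1)$. Conversely, an automorphism preserving each
of them is a product $(g,n)$ by Lemma~\ref{lem:axes}. Here $g$ descends to $S$,
preserves the fibration, acts trivially on its base, and acts on $\Theta$ by
$z\mapsto z+n$. By the claim, $g=f^n$. So the stabilizer is the infinite cyclic
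group generated by $(f,1)$. The two axes contain $\overline{\kk_\mu}$ and
$\overline J$, respectively. We conclude by Proposition~\ref{prop:stab} and
Lemma~\ref{lem:op}\ref{op2}.
\end{proof}

\begin{lemma}\label{lem:abelian}
The pair $(\bZ^r,W)$ is realizable for every representation $W$ of $\bZ^r$.
\end{lemma}

\begin{proof}
The case $r=0$ follows from Lemma~\ref{lem:op}\ref{op1} and \ref{op4}. Let $r=1$.
Denote by $c\in\GL(W)$ the image of the generator, by $c_u$ its unipotent part,
and by $\mu_1,\dots,\mu_m$ its distinct eigenvalues. The pair
$(\bZ^m,\bigoplus_i(J\oplus\kk_{\mu_i}))$ is realizable by
Lemmas~\ref{lem:ell} and \ref{lem:op}\ref{op3}. Let $H\simeq\bG_a\times\bG_m^m$ be
the group of block diagonal matrices whose $2\times2$ blocks are unitriangular
and all equal. Its preimage in $\bZ^m$ is the diagonal $\bZ$. Let
$(z,t_1,\dots,t_m)\in H$ act on the generalized $\mu_i$-eigenspace of $c$ by
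$t_i\exp(z\log c_u)$. This makes $W$ a representation of $H$, in which the
generator of $\bZ$ acts by $c$. So Lemma~\ref{lem:op}\ref{op4} applies.

For arbitrary $r$, let $B\subset\GL(W)$ be the closure of the image of $\bZ^r$, a
commutative group. By Lemma~\ref{lem:op}\ref{op3}, the pair $(\bZ^r,W^{\oplus r})$
is realizable, where the $i$-th generator acts on the $i$-th summand only. Apply
Lemma~\ref{lem:op}\ref{op4} to $B^r$, acting on $W$ through the multiplication
$B^r\to B$.
\end{proof}

\subsection{Polycyclic groups and their extensions}

\begin{proposition}\label{prop:poly}
Let $V$ be a faithful representation of a virtually polycyclic group $\Pi$. Then
$(\Pi,V)$ is realizable.
\end{proposition}

\begin{proof}
Choose an embedding $\Pi\to\GL_n(\bZ)$, and view $\Pi$ as a subgroup of
$\GL_n\times\GL(V)$. Let $H$ be its closure, and $H'=[H,H]$. Write
\[ p\colon H\longrightarrow\GL_n,\qquad q\colon H\longrightarrow H/H' \]
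for the first projection and the quotient map. By Lemma~\ref{lem:index}, we may
replace $\Pi$ with a subgroup of finite index. So we may assume that $H$ is
connected and solvable, and then that $q(\Pi)$ is torsion-free.

The group $H'$ is unipotent. Its subgroup $N=\Pi\cap H'$ is finitely generated,
and dense because it contains $[\Pi,\Pi]$. Moreover, $p(N)\simeq N$ is a subgroup
of $\GL_n(\bZ)$, dense in $p(H')$. By \ref{F4}, we have $\dim H'\leq\dim p(H')$. So
$p$ is injective on $H'$, and
\[ (p,q)\colon H\longrightarrow\GL_n\times H/H' \]
is a closed immersion.

By \ref{F4} again, there is $e\geq1$ such that $g^e\in p(N)$ for all
$g\in p(H')\cap\GL_n(\bZ)$. Any $g\in p(H')$ has the $e$-th root
\[ \sum_{i=0}^{n-1}\binom{1/e}{i}(g-1)^i\in p(H'). \]
Choose $\ell\geq3$ divisible by the denominators of these binomial coefficients.
If $g\in\Gamma_n(\ell)$, then this root lies in $\GL_n(\bZ)$. Therefore
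\begin{equation}\label{eq:cong}
p(H')\cap\Gamma_n(\ell)\subset p(N).
\end{equation}

Let $\Pi_1=\Pi\cap p^{-1}(\Gamma_n(\ell))$, a subgroup of finite index, and let
$A=q(\Pi_1)\simeq\bZ^r$. We claim that
\begin{equation}\label{eq:cut}
(p,q)(\Pi_1)=(\Gamma_n(\ell)\times A)\cap(p,q)(H).
\end{equation}
Indeed, let $(g,a)$ belong to the right-hand side. Multiplying by an element of
$(p,q)(\Pi_1)$, we may assume that $a=1$. Then $g\in p(H')$, so $g=p(u)$ for some
$u\in N$ by \eqref{eq:cong}. Thus $u\in\Pi_1$ and $(g,a)=(p,q)(u)$, as claimed.

Let $W$ be a faithful representation of $H/H'$. By Lemmas~\ref{lem:kummer},
\ref{lem:abelian} and \ref{lem:op}\ref{op3}, the pair
$(\Gamma_n(\ell)\times A,\kk^n\oplus W)$ is realizable. Apply
Lemma~\ref{lem:op}\ref{op4} to the closed subgroup $(p,q)(H)\simeq H$ and to its
representation $V$. In view of \eqref{eq:cut}, the pair $(\Pi_1,V)$ is realizable.
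Lemma~\ref{lem:index} finishes the proof.
\end{proof}

The next statement completes the proof of Theorem~\ref{thm:A}.

\begin{proposition}\label{prop:final}
Let $G$ be a linear locally algebraic group such that $\pi_0(G)$ is virtually
polycyclic. Then $G\simeq\Aut(X)$ for some admissible variety $X$ with nonzero
Euler characteristic.
\end{proposition}

\begin{proof}
Let $\rho\colon G\to\GL(W)$ be faithful, and $H$ the closure of its image. Then
$\rho$ identifies $G^0$ with a closed normal subgroup of $H$. Choose a
representation $\sigma\colon H\to\GL(V)$ with kernel $G^0$. It induces a faithful
representation $\bar\sigma$ of $\Pi=\pi_0(G)$. By Proposition~\ref{prop:poly} and
Lemma~\ref{lem:op}, the pair $(\Pi\times\GL(W),V\oplus W)$ is realizable. The
preimage of the closed subgroup $\{(\sigma(h),h)\mid h\in H\}$ is
\[ G'=\{(\gamma,h)\in\Pi\times H\mid\bar\sigma(\gamma)=\sigma(h)\}. \]
The natural homomorphism $G\to G'$ induces isomorphisms on neutral components and
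on groups of components, so it is an isomorphism. By Lemma~\ref{lem:op}\ref{op4},
we get an admissible variety $X$ with $\Aut(X)\simeq G$, on which $G$ has a fixed
point.

If the Euler characteristic of $X$ is zero, apply Lemma~\ref{lem:blow} to this
fixed point. The automorphism group is unchanged. The new variety is the blow-up
of a point on a product $X\times S$, so its Euler characteristic is
$\dim(X\times S)-1>0$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

We write $H^*$ for the direct sum of all cohomology groups. The idea is that
rational functions act on $H^*(Y,L^m)$ up to an error of lower order in $m$. An
automorphism acting trivially on these spaces must then fix every rational
function.

\begin{lemma}\label{lem:asympt}
Let $Y$ be a smooth projective variety of dimension $d$, and $L$ a line bundle
with $c_1(L)^d\neq0$. Let $g$ be a nontrivial automorphism of $Y$, equipped with
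an isomorphism $g^*L\simeq L$. Then $g$ acts nontrivially on $V_m=H^*(Y,L^m)$ for
all large $m$.
\end{lemma}

\begin{proof}
For a coherent sheaf $\mathcal F$ with support of dimension less than $d$, we have
$\dim H^*(Y,\mathcal F\otimes L^m)=O(m^{d-1})$, see \cite[Ex.~1.2.33]{Laz}. Let
$M_1,M_2$ be line bundles, and $u$ a nonzero section of $M_2$. By the long exact
sequence, the kernel and the cokernel of the multiplication map
\begin{equation}\label{eq:mult}
u\colon H^*(Y,M_1\otimes L^m)\longrightarrow H^*(Y,M_1\otimes M_2\otimes L^m)
\end{equation}
have dimension $O(m^{d-1})$.

Choose a rational function which is not fixed by $g$, and write it as $s/t$,
where $s,t$ are nonzero sections of a line bundle $M$. Then
\[ w=s\cdot g^*t-t\cdot g^*s \]
is a nonzero section of $M\otimes g^*M$. By \eqref{eq:mult} for $u=t$, the subspace
\[ V'_m=\{x\in V_m\mid sx\in tV_m\} \]
has codimension $O(m^{d-1})$ in $V_m$.

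Suppose that $g$ acts trivially on $V_m$. Let $x\in V'_m$, and write $sx=ty$ with
$y\in V_m$. Pulling back by $g$ gives $(g^*s)x=(g^*t)y$. Hence
\[ wx=(g^*t)\,sx-t\,(g^*s)x=(g^*t)\,ty-t\,(g^*t)y=0. \]
So $V'_m$ lies in the kernel of multiplication by $w$. By \eqref{eq:mult} for
$u=w$, we obtain $\dim V_m\leq Cm^{d-1}$, where $C$ does not depend on $m$. But the
Riemann--Roch theorem gives
\[ \dim V_m\geq|\chi(Y,L^m)|=\frac{|c_1(L)^d|}{d!}\,m^d+O(m^{d-1}). \]
Thus $m$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume that $n=\dim X\geq1$. Let $Y\to X$ be the bundle of complete flags
in the tangent bundle, and $d=\dim Y$. The group $G=\Aut(X)$ acts faithfully on
$Y$, and compatibly on the successive quotients $L_1,\dots,L_n$ of the
tautological flag. Put $x_i=c_1(L_i)$.

The Chern classes of $X$ pull back to the elementary symmetric polynomials in the
$x_i$. Also, the class $x_1^{n-1}x_2^{n-2}\cdots x_{n-1}$ has degree $\pm1$ on the
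fibers of $Y\to X$. So the assumption on $X$ provides a homogeneous polynomial of
degree $d$ in the $x_i$ with nonzero degree on $Y$. The $d$-th powers of linear
forms with integer coefficients span the homogeneous polynomials of degree $d$
over $\bQ$. Hence there are integers $a_i$ such that
$L=L_1^{a_1}\otimes\dots\otimes L_n^{a_n}$ satisfies $c_1(L)^d\neq0$.

The line bundle $L$ is $G$-linearized, so each $V_m=H^*(Y,L^m)$ is a
representation of $G$. Let $K_m$ be the kernel of the representation
\[ (N^1(X)\otimes\kk)\oplus V_1\oplus\dots\oplus V_m. \]
By \ref{F1}, the $K_m$ form a decreasing sequence of closed subgroups of an
algebraic group, and this sequence is therefore stationary. Its intersection is
trivial by Lemma~\ref{lem:asympt}. So $K_m$ is trivial for large $m$.
\end{proof}

\begin{thebibliography}{Mum}

\bibitem[BB]{BB} J.~Blanc and M.~Brion, \emph{Abelian varieties as automorphism
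groups of smooth projective varieties in arbitrary characteristics},
arXiv:2102.02459.

\bibitem[Br1]{Br10} M.~Brion, \emph{Some basic results on actions of nonaffine
algebraic groups}, in: Symmetry and spaces, Progr. Math. \textbf{278},
Birkh\"auser, 2010.

\bibitem[Br2]{Br14} M.~Brion, \emph{On automorphisms and endomorphisms of
projective varieties}, arXiv:1304.7472.

\bibitem[Br3]{Br18} M.~Brion, \emph{Automorphism groups of almost homogeneous
varieties}, arXiv:1810.09115.

\bibitem[BS]{BS} M.~Brion and S.~Schr\"oer, \emph{The inverse Galois problem for
connected algebraic groups}, arXiv:2205.08117.

\bibitem[DO]{DO} T.-C.~Dinh and K.~Oguiso, \emph{A surface with discrete and
nonfinitely generated automorphism group}, Duke Math. J. \textbf{168} (2019).

\bibitem[Fl1]{Fl1} M.~Florence, \emph{Realisation of abelian varieties as
automorphism groups}, Ann. Fac. Sci. Toulouse Math. \textbf{32} (2023).

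\bibitem[Fl2]{Fl2} M.~Florence, \emph{Realisation of linear algebraic groups as
automorphism groups}, arXiv:2311.04118.

\bibitem[GP]{GP} F.~Grunewald and V.~Platonov, \emph{Solvable arithmetic groups and
arithmeticity problems}, Internat. J. Math. \textbf{10} (1999).

\bibitem[HM]{HM} G.~Hochschild and G.~D.~Mostow, \emph{Extensions of
representations of Lie groups and Lie algebras, I}, Amer. J. Math. \textbf{79}
(1957).

\bibitem[Kol]{Kollar} J.~Koll\'ar, \emph{Lectures on resolution of singularities},
Ann. of Math. Stud. \textbf{166}, Princeton Univ. Press, 2007.

\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I},
Springer, 2004.

\bibitem[Les]{Les} J.~Lesieutre, \emph{A projective variety with discrete,
non-finitely generated automorphism group}, Invent. Math. \textbf{212} (2018);
arXiv:1609.06391.

\bibitem[LM]{LM} D.~Lombardo and A.~Maffei, \emph{Abelian varieties as automorphism
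groups of smooth projective varieties}, arXiv:1801.02040.

\bibitem[MO]{MO} H.~Matsumura and F.~Oort, \emph{Representability of group
functors, and automorphisms of algebraic schemes}, Invent. Math. \textbf{4}
(1967).

\bibitem[Mum]{Mumford} D.~Mumford, \emph{Abelian varieties}, Oxford Univ. Press,
1970.

\bibitem[Poo]{Poonen} B.~Poonen, \emph{Varieties without extra automorphisms III:
hypersurfaces}, Finite Fields Appl. \textbf{11} (2005).

\bibitem[Rag]{Rag} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups},
Springer, 1972.

\bibitem[SS]{SS} M.~Sch\"utt and T.~Shioda, \emph{Mordell--Weil lattices},
Springer, 2019.

\bibitem[Seg]{Segal} D.~Segal, \emph{Polycyclic groups}, Cambridge Tracts in Math.
\textbf{82}, Cambridge Univ. Press, 1983.

\bibitem[Spa]{Spanier} E.~Spanier, \emph{The homology of Kummer manifolds}, Proc.
Amer. Math. Soc. \textbf{7} (1956).

\bibitem[Swa]{Swan} R.~G.~Swan, \emph{Representations of polycyclic groups}, Proc.
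Amer. Math. Soc. \textbf{18} (1967).

\bibitem[Tit]{Tits} J.~Tits, \emph{Free subgroups in linear groups}, J. Algebra
\textbf{20} (1972).

\end{thebibliography}

\end{document}
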